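# A Parameterized Approximation Dichotomy of MinCSP over All Finite Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $\mathrm{MinCSP}(\Gamma)$ we seek an assignment that violates as few constraints as possible in an instance over a finite constraint language $\Gamma$. Dabrowski, Jonsson, Ordyniak, Osipov and Wahlström studied linear equations over finite rings as a step towards determining which of these problems are FPT-approximable within a constant, with the solution cost $k$ as the parameter. We give the classification for all finite languages over finite domains. If the core of $\Gamma$ has a near-unanimity polymorphism, then there is a deterministic constant-factor approximation running in time $2^{k^{O(1)}}n^{O(1)}$. Otherwise, approximation within any constant is W[1]-hard. The same condition characterizes, unconditionally, the languages whose unsatisfiable subinstances have the fractional Erdős–Pósa property.

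## 1 Introduction

We first recall what is known for rings and for general CSPs. We then state the results and explain how they are proved.

**Ring background.** In $\text{Min-}r\text{-Lin}(R)$, we delete as few equations as possible to make a system of $r$-variable linear equations over a ring $R$ consistent. Dabrowski et al. [7] obtained constant-factor FPT-approximations for $r=2$ over *Bergen* rings. They ruled such algorithms out for $r\ge3$ and for non-*Helly* rings, and they later found the optimal factor for $\mathbb Z_m$ [8]. Their motivation was a classification of finite-domain MinCSP. They observed that in every known classification, inapproximability comes from Hitting Set or Maximum Likelihood Decoding (MLD).

**CSP background.** For Boolean languages, Bonnet et al. [5] classified constant-factor FPT-approximability, and Kim et al. [19] classified exact solvability in FPT time.

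An operation $g$ of arity at least three is a *near-unanimity* (NU) operation if $g(a,\dots,a,b,a,\dots,a)=a$ for every position of $b$. For languages containing equality and constants, an NU polymorphism is necessary for constant-factor approximation in polynomial time unless P = NP [10]. Related results concern minimum-cost CSPs [11, 21]. On the algorithmic side, Dalmau et al. [9] gave robust algorithms with polynomial loss for all NU languages. These bound the *fraction* of violated constraints, and they give no bound in terms of the optimum alone.

**Summary of results.** Our main result is the following.

> **Theorem 1.** Let $\Gamma$ be a finite constraint language over a finite domain.
>
> 1. If the core of $\Gamma$ has an NU polymorphism, then $\mathrm{MinCSP}(\Gamma)$ is FPT-approximable within a constant, in deterministic time $2^{k^{O(1)}}n^{O(1)}$.
> 2. Otherwise, Hitting Set or MLD reduces to $\mathrm{MinCSP}(\Gamma)$ with constant-factor loss, and approximation within any constant is W[1]-hard.

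The language need not contain equality or constants, and the criterion is decidable [2]. The theorem also covers nonnegative finite-valued CSPs, since replacing each cost function by its zero set changes costs by a constant factor.

Let $\mathrm{opt}^*(I)$ be the least total weight of a nonnegative weighting of the constraints of $I$ in which every unsatisfiable subinstance has weight at least 1. Clearly $\mathrm{opt}^*(I)\le \mathrm{opt}(I)$.

> **Theorem 2.** If the core of $\Gamma$ has an NU polymorphism, then an assignment violating at most $(2+\mathrm{opt}^*(I))^{O(1)}$ constraints can be found in polynomial time. Otherwise, there are instances with bounded $\mathrm{opt}^*$ and unbounded $\mathrm{opt}$.

**FPT approximation algorithm.** We view a fractional solution as lengths on the constraints. The usual way to round it is to cut at a random distance from a source. The difficulty is that an implication may depend on side conditions, and one side condition may serve many implications at unrelated distances. We show that, with an NU polymorphism, all side conditions that matter lie at about the same distance as the implication itself.

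This gives two rounding theorems. The first deletes polynomially many constraints and makes every value without a short refutation feasible. The second loses only a constant factor, but it needs a *selector*: a consistent rule for picking one value from each set of values. Selectors do not exist even for Edge Bipartization. We show, however, that they exist once the values of each variable are ordered by first occurrence in a sequence of assignments.

The algorithm alternates between the two theorems. In each phase it fixes the few constraints deleted by the first theorem according to a local distribution, and it uses the second theorem to halve a potential. If no suitable local distribution exists, it obtains a cutting plane.

Several ingredients are borrowed. Induction on the level at which a variable's set of values stabilizes comes from [3, 9]. The counting in Lemma 12 is modelled on Gupta's argument for Directed Multicut [15]. Lemma 8 uses the minimal-set technique of tame congruence theory [17]. Generating local distributions only when needed follows Guruswami and Sinop [16].

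**Lower bounds.** If the polymorphisms do not generate a congruence modular variety, we express arbitrarily long disjunctions by gadgets of linear size. Non-modularity was used in a similar spirit in [6]. In the remaining case, Barto's theorem [2] leads to linear equations.

**Roadmap.** Section 2 contains preliminaries. Section 3 analyses long implications, and Section 4 proves the rounding theorems. The algorithm is in Section 5, the lower bounds are in Section 6, and open problems are in Section 7.

## 2 Preliminaries

A factor-$c$ *FPT-approximation* receives $(I,k)$ and runs in time $f(k)\|I\|^{O(1)}$. It either returns an assignment violating at most $ck$ constraints or correctly reports that $\mathrm{opt}(I)>k$. The *core* of $\Gamma$ is its restriction to a smallest image of an endomorphism. Passing to the core does not change which subinstances are satisfiable, so we assume that $\Gamma$ is a core. All constants may depend on $\Gamma$.

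### 2.1 Near-Unanimity Algebras

Until Section 6, $A$ is a set of size $q$ with an NU operation $g$ of arity $d+1$. A *relation* is a subalgebra of a power of $(A,g)$, and $\mathrm{Sg}$ denotes the generated subalgebra. CSP instances with relations of bounded arity are solvable in polynomial time.

For relations $B\subseteq C$, we say that $B$ *absorbs* $C$, written $B\lhd C$, if $g$ returns an element of $B$ whenever one argument is in $C$ and all others are in $B$. Singletons are absorbing, and absorption is preserved by conjunctions and projections.

**Theorem 3** (Baker and Pixley [1]). *A tuple belongs to a relation if each of its projections to at most $d$ coordinates belongs to the corresponding projection of the relation.*

**Theorem 4** (Barto, Kozik and Willard [3]). *Let $B$ be a nonempty subalgebra and $C\lhd C'\subseteq B^n$. If $C$ projects onto $B$ in every coordinate and $C'$ contains all constant tuples, then $C$ contains a constant tuple.*

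A *tree of* an instance $\mathcal P$ is an instance that maps homomorphically to $\mathcal P$ and whose incidence graph is a tree. We call $\mathcal P$ *arc consistent* if all its trees are satisfiable. Equivalently, the domains can be shrunk to nonempty subalgebras so that every restricted constraint projects onto the domains of its variables. The following use of Theorem 4 is known; compare [3, 20].

**Lemma 5.** *Let $\mathcal P'$ be arc consistent and obtained from $\mathcal P$ by replacing domains and relations with absorbing ones. Suppose that every value in the $\mathcal P$-domain of a variable $y$ occurs in a solution of $\mathcal P$. Then $y$ can be fixed to a value so that $\mathcal P'$ stays arc consistent.*

*Proof.* Let $B$ be the set of values of $y$ that survive arc consistency in $\mathcal P'$. It is defined by some tree. Suppose that for every $a\in B$, some tree becomes unsatisfiable when all its copies of $y$ are set to $a$. Take the disjoint union of these trees, mark their copies of $y$, and attach the tree defining $B$ to each marked copy.

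Let $C$ be the relation that this forest defines on the marked copies. Let $C'$ be defined in the same way using $\mathcal P$, and then restricted to $B$ in each coordinate. Theorem 4 gives a constant tuple in $C$, a contradiction. ∎

### 2.2 Networks

A *network* has variables $V$ with domain $A$, binary *hard* constraints, and one *soft* constraint $x\in R_x$ for each $x$ in a set $U\subseteq V$. For $K\subseteq U$, let $\mathrm{Sol}(K)$ be the set of assignments satisfying the hard constraints and the soft constraints of $K$. The members of $\mathrm{Sol}(\emptyset)$ are *hard solutions*.

An instance over an NU language with domain $D$ and maximum arity $r$ becomes a network over $A=D^r$ as follows. Introduce one variable $x$ per constraint. Let $R_x$ express that constraint, including the equalities caused by repeated variables. When two constraints share an original variable, a hard constraint equates the coordinates of its first occurrences in them. Every hard relation projects onto $A$ on both sides. Moreover, a uniformly random hard solution is uniform at every variable.

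A *length function* is a map $\ell:U\to\mathbb Q_{\ge0}$. Write $\ell(K)=\sum_{x\in K}\ell(x)$ and $\|\ell\|=\ell(U)$. A set $K$ *refutes* a condition $P$, such as a partial assignment, if no member of $\mathrm{Sol}(K)$ satisfies $P$. Define
$$\lambda(P)=\min\{\ell(K): K\text{ refutes }P\},$$
with $\min\emptyset=\infty$. Note that $\lambda(P)\le\sum_{a\in A}\lambda(P\wedge x=a)$.

## 3 Paths of Implications

### 3.1 Filters and Ideals

A *path* consists of variables $x_0,\dots,x_n$, nonempty sets $H_0,\dots,H_n\subseteq A$, and *steps* $K_1,\dots,K_n\subseteq U$. We require $\mathrm{Sol}(K_i)$ to project onto $H_{i-1}$ at $x_{i-1}$ and onto $H_i$ at $x_i$. Let $Q_i$ be the projection of $\mathrm{Sol}(K_i)$ to $(x_{i-1},x_i)$. The *relation of the path* is $Q_1\circ\dots\circ Q_n$.

The *unfolding* of the path consists of $n$ disjoint copies of the network. Copy $i$ has all hard constraints and the unary constraints of $K_i$. An equality joins the occurrences of $x_i$ in copies $i$ and $i+1$. By the definition of a path, **every solution of a sequence of consecutive copies extends to the whole unfolding**. We use this fact throughout.

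The variables of the unfolding are called *nodes*, and $\bar y$ is the variable of which $y$ is a copy. An assignment to $V$ is also regarded as an assignment to the nodes.

Let $J$ be a satisfiable instance obtained from consecutive copies, possibly by changing or deleting unary constraints. Let $D_y$ be the set of values that its solutions take at $y$. A *polynomial* of $J$ is a term in $g$ with some arguments fixed to solutions of $J$. A polynomial $p$ acts at each node $y$ by an operation $p_y$ on $A$, and it preserves every constraint of $J$.

Fix a ternary polynomial $m$ that is *protective*, meaning that $m_y(a,b,a)$ does not depend on $b$ for any $y$ and $a$.

- A *filter* at $y$ is a nonempty $F\lhd D_y$ with $m_y(D_y,F,F)\cup m_y(F,D_y,F)\subseteq F$.
- An *ideal* at $y$ is a nonempty $G\lhd D_y$ with $m_y(G,G,D_y)\cup m_y(G,D_y,G)\subseteq G$.

Reversing the arguments of $m$ exchanges the two notions.

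A *conflict* $(s,F;t,G)$ consists of a filter $F$ at $s$ and an ideal $G$ at $t$ such that no solution has both $s\in F$ and $t\in G$. Let $F_y$ be the set of values at $y$ of solutions with $s\in F$. Define $G_y$ likewise from the solutions with $t\in G$. These are a filter and an ideal at $y$. The node $y$ is *tied* if $F_y\cap G_y=\emptyset$.

A unary polynomial $p$ *respects* the conflict if $p_s(F)\subseteq F$ and $p_t(G)\subseteq G$. It then maps every $F_y$ and every $G_y$ into itself.

**Lemma 6.** *If $y$ is not tied, then some respecting polynomial maps all of $A$ at $y$ to a single element of $D_y$.*

*Proof.* Take solutions $\alpha,\beta$ with $\alpha(t)\in G$, $\beta(s)\in F$ and $\alpha(y)=\beta(y)$. Use $z\mapsto m(\alpha,z,\beta)$. ∎

We call this polynomial a *repair* of $y$.

**Lemma 7.** *Some respecting polynomial is constant on $F_y$ for every node $y$. The same holds for the sets $G_y$.*

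*Proof.* By composition and symmetry, it suffices to treat one set $F_y$. Choose a respecting $p$ with $X=p_y(F_y)$ as small as possible. Every respecting polynomial is then injective on $X$.

Fix a solution $\alpha$ with $\alpha(t)\in G$, and put $u*v=p(m(\alpha,u,v))$. Any $*$-product of a variable $z$ and solutions with $s\in F$, in which $z$ occurs, is a respecting polynomial in $z$. In particular, $z\mapsto z*z$ permutes $X$. After composing $*$ with a power of this map, we may assume that $v*v=v$ on $X$.

Suppose that $v\neq v'$ lie in $X$. Let $C$ consist of the pairs $(r_y(v),r_y(v'))$ with $r$ respecting. Then $C$ absorbs the analogous relation for arbitrary unary polynomials, which is reflexive on $D_y$.

Let $w$ be a $*$-product of $v$'s and $v'$'s that contains $v$. Replace one occurrence of $v$ by $v*z$, and realize the remaining entries by solutions with $s\in F$. This shows that $(w,w')\in C$ for a product $w'$ that again contains $v$. Hence the digraph $C$ has a cycle.

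Apply Theorem 4 on the subalgebra of vertices lying on two-way infinite walks of $C$. We obtain a loop in $C$, contradicting injectivity on $X$. ∎

Conflicts arise from idempotent relations.

**Lemma 8.** *Consider a path with $H_0=H_n$ whose relation satisfies $Q\circ Q=Q$. Let $s$ be $x_0$ in the first copy and let $t$ be $x_n$ in the last copy. Suppose that*
$$(b,u)\in Q,\qquad (u',b')\in Q,\qquad (b,b')\notin Q. \tag{1}$$
*Then the unfolding has a protective polynomial $m$, a conflict $(s,F;t,G)$, and a unary polynomial $E$ with $E_s(u)\in F$ and $E_t(u')\in G$.*

*Proof.* Write $a\le a'$ for $(a,a')\in Q$, and let $L=\{a:a\le a\}$. By idempotence and finiteness, $a\le a'$ implies $a\le l\le a'$ for some $l\in L$. In particular, every element of $H_0$ has elements of $L$ below and above it.

Each $l\in L$ is the value at both $s$ and $t$ of some solution. So every polynomial of the algebra $L$ lifts to a polynomial of the unfolding that acts identically at $s$ and $t$ and preserves $\le$.

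Choose $l,l'\in L$ with $b\le l\le u$ and $u'\le l'\le b'$. Call a pair $(a,a')$ *bad* if $a\not\le a'$. The pair $(l,l')$ is bad. Among its bad images under unary polynomials of $L$, choose a pair $(1,0)=(E(l),E(l'))$ such that every bad image of $(1,0)$ can be mapped back to $(1,0)$. Let $e$ be a unary polynomial with $e\circ e=e$ that fixes $0$ and $1$ and has smallest possible range $X$ on $L$. We claim:

$(*)$ If $(p(1),p(0))$ is bad, then $p$ is injective on $X$.

Indeed, some $r\circ p$ fixes $0$ and $1$, and an idempotent power of $e\circ r\circ p\circ e$ must have range $X$.

Change the arguments of $e(g(1,\dots,1))$ to $0$ one at a time. Some two consecutive values form a bad pair. Thus there is a term $h(x,z,y)=g(x,\dots,x,z,y,\dots,y)$ such that $f(z)=e(h(0,z,1))$ maps $(1,0)$ to a bad pair. By $(*)$, $f$ permutes $X$, and its inverse on $X$ is a power of $f$. Put
$$m(x,z,y)=e\big(h(e(x),f^{-1}(e(z)),e(y))\big).$$
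Its lift is protective, since $h(x,z,x)=x$. On $L$ we have $m(x,z,x)=e(x)$ and $m(0,z,1)=e(z)$.

Let $c\in X$. The polynomials $m(\cdot,c,1)$ and $m(0,c,\cdot)$ map $(1,0)$ to $(1,c)$ and $(c,0)$, respectively. Compose the first with $m(\cdot,1,1)$ and the second with $m(0,0,\cdot)$. Each of the latter two maps identifies $0$ and $1$, so neither composite is injective on $X$. Now $(*)$ gives
$$1\le m(c,1,1)\qquad\text{and}\qquad m(0,0,c)\le0.$$
These inequalities hold for all $c\in L$, because $m$ first applies $e$.

By monotonicity, $F=\{v:1\le v\}$ is a filter at $s$ and $G=\{v:v\le0\}$ is an ideal at $t$. They form a conflict since $1\not\le0$. Finally, $E(u)\in F$ and $E(u')\in G$. ∎

### 3.2 Crossing a Threshold

Fix a length function $\ell$, a partial assignment $\Pi$ called the *source*, and a threshold $\theta$. For $C\subseteq A$, let
$$\varphi(x,C)=\lambda(\Pi\wedge x\notin C),\qquad \rho(x)=\min_{C\subseteq A}|\varphi(x,C)-\theta|.$$
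Thus $\varphi(x,C)$ is the length needed to derive $x\in C$ from the source. With $c_0=(4d+4)q$, define new lengths
$$\ell_{\Pi,\theta}(x)=\ell(x)\sum_{a:\ \rho(x)<c_0\lambda(x=a)}\frac1{\lambda(x=a)},$$
where $1/\infty=0$. The term for $a$ is present for a set of thresholds of measure at most $2^{q+1}c_0\lambda(x=a)$. Hence
$$\int_4^5\ell_{\Pi,\theta}(x)\,d\theta=O(\ell(x)). \tag{2}$$

For a unary polynomial $E$ of $J$, write $\varphi_E(y,C)=\varphi(\bar y,E_y^{-1}(C))$. Suppose that every $\psi\in\mathrm{Sol}(K)$ with $E(\psi)(y)\in C$ has $E(\psi)(y')\in C'$. Then
$$\varphi_E(y',C')\le\varphi_E(y,C)+\ell(K). \tag{3}$$

Given $E$ and a conflict $(s,F;t,G)$, we use three terms.

- A filter $\Phi$ at $y$ is *true* if $\varphi_E(y,\Phi)\le\theta$.
- A node $y$ is *up* if some true filter at $y$ contains $F_y$ and is disjoint from $G_y$.
- A node $y$ is *tame* if $\lambda(\bar y=a)\le\rho(\bar y)/c_0$ whenever $E_y(a)\notin D_y$.

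Tameness persists when constraints are deleted. Call a node *constrained* if it has a unary constraint. The data $(J,m,E,s,F,t,G)$ form a *gate over* $K^*\subseteq U$ if the following hold.

1. The nodes $s,t$ are constrained and tame, $F$ is true, and $t$ is not up.
2. If a node $y$ with unary constraint $B$ is not tame, then either $E_y(A)\subseteq B$, or $\bar y\in K^*$ and $B=R_{\bar y}$.

**Lemma 9.** *If there is a gate over $K^*$, then $\ell_{\Pi,\theta}(K^*)\ge1/2$.*

*Proof.* Choose a gate with the fewest constrained nodes and, subject to that, with $\sum_y|F_y|$ maximum. Replace the constraint of every tame constrained node $y$ by $D_y$. This changes no solution. Afterwards, deleting another constraint leaves these sets $D_y$ unchanged, and it can only enlarge the sets $F_y$.

*Every constrained node is tied.* The nodes $s,t$ are tied. If another constrained node is not, delete its constraint. A repair maps any new solution with $s\in F$ and $t\in G$ to an old one, so the conflict survives. We obtain a smaller gate.

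*If a tame constrained node $y$ is up, then $F_y$ is true.* A witnessing filter $\Phi$ gives a gate with conflict $(y,\Phi;t,G)$. No set $F_z$ shrinks, so $\Phi=F_y$ by maximality.

*At most $2d+2$ constrained nodes are tame.* Otherwise there is a set $Y$ of $d+1$ tame constrained nodes, distinct from $s$ and $t$, of which either all or none are up. For $y\in Y$, let $J_y$ be $J$ without the constraint at $y$.

Suppose that all are up, and let $z\in Y\setminus\{y\}$. By minimality, $(z,F_z;t,G)$ is not a conflict in $J_y$. So $J_y$ has a solution with $z\in F_z$ and $t\in G$. Take a solution $\beta$ of $J$ with $\beta(s)\in F$, and combine these solutions for the different $z$ by the operation $m(\cdot,\cdot,\beta)$. The filter and ideal rules yield one solution $u_y$ of $J_y$ with $t\in G$ and with $z\in F_z$ for all $z\in Y\setminus\{y\}$.

Apply the polynomial of Lemma 7 to each $u_y$, and then apply $g$ to the $d+1$ results. At each $z\in Y$, all but one of the arguments equal the same element of $F_z$. We therefore obtain a solution of $J$ with $z\in F_z$ and $t\in G$. This contradicts that $z$ is tied.

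If none is up, then by minimality $(s,F;z,G_z)$ is not a conflict in $J_y$. The symmetric argument applies.

*Counting the length.* Let $X$ be the set of variables in $K^*$ that have a constrained copy which is not tame. Form $K$ from $X$ by adding, for every tame constrained $y$ and every $a$ with $E_y(a)\notin D_y$, a shortest refutation of $\bar y=a$. Then $E$ maps $\mathrm{Sol}(K)$ to solutions of $J$. Put $\varepsilon=\ell(K)$, and let $y$ be constrained.

- If $y$ is not up, then $F_y$ is not true. By (3), $\theta<\varphi_E(y,F_y)\le\theta+\varepsilon$. Taking $y=t$ shows that $\varepsilon>0$.
- If $y$ is up, let $\Phi$ be a witness. The values at $t$ of solutions with $y\in\Phi$ form a filter that contains $F_t$ and avoids $G$. This filter is not true, so $\theta-\varepsilon<\varphi_E(y,\Phi)\le\theta$.

In both cases $\rho(\bar y)\le\varepsilon$. Hence $\varepsilon\le\ell(X)+(2d+2)q\varepsilon/c_0$, which gives $\ell(X)\ge\varepsilon/2$.

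Every $x\in X$ has a value $a$ that is refuted by $K$ and satisfies $\lambda(x=a)>\rho(x)/c_0$. Thus $\ell_{\Pi,\theta}(x)\ge\ell(x)/\varepsilon$. Summing over $X$ finishes the proof. ∎

**Lemma 10.** *Consider a path with $\ell(K_i)\le1$ for all $i$. Let $(s,F;t,G)$ be a conflict in its unfolding, where the copy of $s$ is not later than the copy of $t$. Suppose that some unary polynomial $E$ satisfies*
$$\varphi_E(s,F)\le\theta-2\qquad\text{and}\qquad\varphi_E(t,A\setminus G)>\theta+2.$$
*Then $\ell_{\Pi,\theta}(K_i)\ge1/4$ for some $i$.*

*Proof.* Suppose not. By (3), the nodes $s$ and $t$ lie in different copies. Call a copy *free* if each of its constrained nodes $y$ has $\ell(\bar y)=0$ or $E_y(A)\subseteq R_{\bar y}$.

We process the copies between $s$ and $t$ in order, changing $E$ and $(s,F)$. We maintain a conflict with $\varphi_E(t,A\setminus G)>\theta+2$ such that all processed copies after the copy of $s$ are free. Moreover, either $(s,F)$ is the original pair and $\varphi_E(s,F)\le\theta-2$, or $s$ is constrained and tame and $F$ is true.

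To process copy $i$, follow $E$ by repairs of all its untied constrained nodes. This does not increase $\varphi_E(s,F)$ or decrease $\varphi_E(t,A\setminus G)$. It also preserves tameness and freeness. Let $T\subseteq K_i$ correspond to the tied constrained nodes of the copy. If $\ell(T)=0$, the copy is now free.

Otherwise, some $x\in T$ has no value $a$ with $\rho(x)/c_0<\lambda(x=a)\le\ell(T)$. Indeed, if every $x\in T$ had one, then $\ell_{\Pi,\theta}(T)\ge1$. Let $y$ be the node of $x$ in copy $i$. The polynomial $E$ maps $\mathrm{Sol}(T)$ to solutions of this copy. So $T$ refutes every $a$ with $E_y(a)\notin D_y$, and $y$ is tame.

If $y$ is up, witnessed by $\Phi$, replace $(s,F)$ by $(y,\Phi)$. While $(s,F)$ is the original pair, this case always occurs by (3).

If $y$ is not up, let $j$ be the copy of $s$. Then copies $j,\dots,i$ with the conflict $(s,F;y,G_y)$ form a gate over $K_j\cup K_i\cup\ell^{-1}(0)$. By Lemma 9, one of $K_j,K_i$ has new length at least $1/4$, contrary to our assumption.

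We therefore reach the copy of $t$. Only this copy and the copy of $s$ contribute length, so (3) gives $\varphi_E(t,A\setminus G)\le\theta+2$. This is a contradiction. ∎

A path is *wide for* $\Pi$ if $\lambda(\Pi)>9$ and the hypothesis of Lemma 8 holds with $u=\Pi(x_0)$ and $u'=\Pi(x_n)$. The resulting conflict has
$$\varphi_E(s,F)=0\qquad\text{and}\qquad\varphi_E(t,A\setminus G)>9. \tag{4}$$
If the steps have length at most 1, then Lemma 10 applies for every $\theta\in[4,5]$.

### 3.3 From Trees to Wide Paths

We use Simon's factorization forest theorem [22]. It says that every word over a finite semigroup is the leaf sequence of an ordered tree whose height is bounded in terms of the semigroup. Each inner node of this tree either has two children, or has children whose products all equal one idempotent.

**Lemma 11.** *There is a constant $N_0$ with the following property. Let $\Pi$ be a partial assignment, and let $W\subseteq V$ have nonempty domains $H_x$. For each tuple $\mathbf x$ of at most $d$ distinct variables of $W$, let $T'(\mathbf x)\lhd T(\mathbf x)$ be relations on these domains. Let $K(\mathbf x)\subseteq U$ have length at most 1, and assume the following.*

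- *$\mathrm{Sol}(K(\mathbf x))$ projects into $T(\mathbf x)$, and onto $H_x$ for each $x$ in $\mathbf x$.*
- *The members of $\mathrm{Sol}(K(\mathbf x))$ that extend $\Pi$ project into $T'(\mathbf x)$.*

*Suppose that the instance formed by the $T'(\mathbf x)$ is not arc consistent. Then there is a set $X$ of at most $N_0$ variables such that every $\Pi'\supseteq\Pi$ that is defined on $X$ and has $\lambda(\Pi')>9$ has a wide path with steps of the form $K(\mathbf x)$.*

*Proof.* Take an unsatisfiable tree. Replace primed constraints by unprimed ones for as long as it stays unsatisfiable. At least one primed constraint remains, since the unprimed relations project onto the domains. At most $d$ remain: otherwise, relax $d+1$ of them one at a time and apply $g$ to the resulting solutions.

Branches without primed constraints can be pruned. What remains consists of boundedly many constraints, joined by boundedly many chains of unprimed constraints. Put the variables of the former into $X$.

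Each chain gives a path with steps $K(\mathbf x)$. Take a Simon tree for its word $Q_1\cdots Q_n$. Starting at the root, visit the first and the last child recursively, and put the end variables of all visited nodes into $X$. The size of $X$ stays bounded.

The assignment $\Pi'$ extends to a member of every $\mathrm{Sol}(K(\mathbf x))$. So it satisfies the constraints outside the chains, and it must violate the relation of one of the paths. Descend through the visited nodes whose relations it violates. We cannot end at a leaf or at a node with two children. So we end at an idempotent node whose first and last child are satisfied. Its middle children form a wide path. ∎

## 4 Rounding Fractional Solutions

In this section, lengths are multiples of $1/N$. "Polynomial time" means polynomial in the input size, $N$ and $\|\ell\|$. We first prove existence and treat computation in Section 4.3.

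Both theorems use the same induction. Let $H_x=\{a:\lambda(x=a)>1\}$ be the set of *heavy* values of $x$. We argue by downward induction on a lower bound $j$ for $|H_x|$ over all $x\in U$. When $j=q+1$, the set $U$ is empty and both statements are trivial.

In the inductive step, $M$ is a sufficiently large constant and $\ell_0=M\ell$. We apply Section 3 to $\ell_0$. We select some sources, each with a threshold in $[4,5]$, and put
$$\ell_1=\ell_0+5\sum_{(\Pi',\theta)\text{ selected}}(\ell_0)_{\Pi',\theta},\qquad \ell^+=M\ell_1.$$
Write $\lambda_0$ and $\lambda^+$ for refutation lengths under $\ell_0$ and $\ell^+$. A path is *fine* if every step has $\ell_1$-length at most 1. By Lemma 10, **no fine path is wide for a selected source**.

Let $U^+$ consist of those $x\in U$ for which $\lambda^+(x=a)>1$ for some $a\notin H_x$. The induction hypothesis applies to the network with soft constraints $U^+$ and lengths $\ell^+$.

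Let $W=U\setminus U^+$. For $x\in W$, some set $K_x$ with $\ell^+(K_x)\le q$ refutes all values outside $H_x$. Consequently,
$$K\supseteq K_x\text{ and }\ell^+(K)\le M\ \Longrightarrow\ \ell_1(K)\le1\text{ and }\mathrm{Sol}(K)\text{ projects onto }H_x\text{ at }x. \tag{5}$$
Finally, $H_x\subseteq R_x$ whenever $\ell(x)\le1$.

### 4.1 Making All Heavy Values Feasible

**Lemma 12.** *One can select sources so that $\|\ell_1\|=O(\|\ell\|+\|\ell\|^3)$ and no fine path is wide for any source.*

*Proof.* While some fine path is wide for some source, select this source. By (2), we can choose its threshold so that the added length is $O(\|\ell\|)$.

A source *separates* $(x,C,x',C')$ if $\varphi(x,C)\le2$ and $\varphi(x',C')>7$. Give this quadruple weight $\ell_0(x)\ell_0(x')$. The total weight is $4^q\|\ell_0\|^2$. It suffices to show that each new source separates quadruples of total weight at least 1 that no earlier source separates.

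Take the conflict in (4), and follow $E$ by repairs of all untied nodes. By (3), the variables of the tied constrained nodes have total $\ell_0$-length more than 9. Take the shortest initial sequence of copies in which these variables have length at least 1. Their length there is at most 2. Hence every tied constrained node $y$ in these copies has $\varphi_E(y,F_y)\le2$.

Fix such a $y$ and pass to the conflict $(y,F_y;t,G)$. Follow $E$ by repairs of all nodes that are untied for this conflict, obtaining $E'$. From the copy of $y$ onwards, the variables of the tied constrained nodes have length more than 7. So there is a final sequence of copies, all later than that of $y$, in which they have length between 1 and 2.

Let $y'$ be a tied constrained node in this final sequence. By (3), $\varphi_{E'}(y',A\setminus G_{y'})>7$. The new source therefore separates
$$\big(\bar y,\ (E'_y)^{-1}(F_y),\ \bar y',\ (E'_{y'})^{-1}(A\setminus G_{y'})\big).$$
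Also, $(y,F_y;y',G_{y'})$ is a conflict. If an earlier source separated this quadruple, then Lemma 10 would show that the path is not fine. Taking one $y$ per variable, and for each $y$ one $y'$ per variable, gives weight at least 1. ∎

**Theorem 13.** *In polynomial time one can find a set $Z\subseteq U$ of size $(2+\|\ell\|)^{O(1)}$, together with a refutation of length at most 1 for every partial assignment on at most $d$ variables that is refuted by $U\setminus Z$.*

*Proof.* We may assume that $\lambda(\emptyset)>1$, and then $H_x\ne\emptyset$ for $x\in W$. Select sources by Lemma 12, and let $Z^+$ be given by induction. Put $Z=Z^+\cup\{x:\ell(x)>1\}$ and $S=\mathrm{Sol}(U^+\setminus Z^+)$.

We prove the following by induction on $|W'|$ for $W'\subseteq W$: every partial assignment $p$ on at most $d$ variables with $\lambda(p)>1$ extends to a member of $S$ that has $x\in H_x$ for all $x\in W'$. The case $W'=W$ gives the theorem. The case $W'=\emptyset$ holds by the choice of $Z^+$.

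For $\mathbf x$ in $W'$, let $T(\mathbf x)$ be the projection of $S$ to $\mathbf x$, restricted to the sets $H_x$. Define $T'(\mathbf x)$ likewise from the members of $S$ that extend $p$. By Theorem 3, it suffices to solve the primed instance.

Every $a\in H_x$ occurs in a solution of the unprimed instance, by the claim for $W'\setminus\{x\}$ and the assignment $x=a$. By repeated use of Lemma 5, it therefore suffices to show that the primed instance is arc consistent.

Let $K(\mathbf x)$ contain the sets $K_x$ for $x$ in $\mathbf x$. For every assignment to at most $d$ variables of $\mathbf x$ and $p$ that does not extend to $S$, add a refutation of $\ell^+$-length at most 1. Then $\ell^+(K(\mathbf x))\le M$. By (5) and Theorem 3, these sets satisfy the assumptions of Lemma 11.

If the primed instance is not arc consistent, take the set $X$ from that lemma. Extend $p$ one variable at a time to an assignment $\Pi'$ defined on $X$ with $\lambda_0(\Pi')>Mq^{-N_0}\ge9$. We obtain a fine wide path, contradicting Lemma 12. ∎

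### 4.2 Networks with a Selector

A *selector* gives, for every variable $x$, a map $\mathrm{sel}_x$ from the nonempty subalgebras of $A$ to $A$, subject to three conditions.

- $\mathrm{sel}_x(\{a\})=a$.
- $\mathrm{sel}_x(C)\in R_x$ whenever $x\in U$ and $C\subseteq R_x$.
- If $S$ is a nonempty subalgebra of hard solutions with projections $S_x$, then $x\mapsto\mathrm{sel}_x(S_x)$ is a hard solution.

**Theorem 14.** *Suppose we are given a network with a selector, lengths $\ell$, costs $c:U\to\mathbb Q_{\ge0}$, and a partial assignment $\Pi$. In polynomial time one can find either a refutation of $\Pi$ of length at most 1, or a set $Z$ of cost $O(\sum_x c(x)\ell(x))$ such that $U\setminus Z$ does not refute $\Pi$.*

*Proof.* Assume that $\lambda(\Pi)>1$. We first construct a constant number of sources. Let $\gamma=1/(q^d+dq)$. For $i=1,\dots,qN_0+1$, put
$$H^i_x=\{a:\lambda(\Pi\wedge x=a)>\gamma^i\},\qquad V_i=\{x:H_x^i=H_x^{i+1}\}.$$

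Let $\mathbf x$ be a tuple of at most $d$ variables of $V_i$. Consider the conditions $\Pi\wedge x=a$, with $x$ in $\mathbf x$, and $\Pi\wedge\mathbf x=\mathbf a$. Let $K$ be the union of shortest refutations of those that have $\lambda\le\gamma^{i+1}$. Then $\ell(K)\le\gamma^i$. So the members of $\mathrm{Sol}(K)$ that extend $\Pi$ form a subalgebra that projects onto $H^i_x$ for each $x$ in $\mathbf x$. The selector maps this subalgebra to one of its own members.

Define $\Pi_i$ by extending $\Pi$ with $x=\mathrm{sel}_x(H_x^i)$ for all $x\in V_i$. We have shown that $\lambda(\Pi\wedge\mathbf x=\Pi_i(\mathbf x))>\gamma^{i+1}$ for every such tuple $\mathbf x$. Theorem 3 gives $\lambda(\Pi_i)>\gamma^{i+1}$, and hence $\lambda_0(\Pi_i)>9$. Each variable lies outside at most $q$ of the sets $V_i$. Thus any $N_0$ variables lie in a common $V_i$.

Select all the sources $\Pi_i$. By (2), their thresholds can be chosen so that $\sum_x c(x)\ell^+(x)=O(\sum_x c(x)\ell(x))$.

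For $\mathbf x$ in $W$, let $K(\mathbf x)$ contain the sets $K_x$ for $x$ in $\mathbf x$. Add an $\ell^+$-shortest refutation of each condition $\Pi\wedge\mathbf x=\mathbf a$ that has $\lambda^+\le1$. Let $T(\mathbf x)$ be the projection of $\mathrm{Sol}(K(\mathbf x))$. Let $T'(\mathbf x)$ be the projection of its members that extend $\Pi$.

The primed instance is arc consistent. Otherwise, (5) and Lemma 11 would give a fine path that is wide for some $\Pi_i$.

Apply the selector to the arc consistent domains, obtaining an assignment $\pi$ on $W$. It satisfies every $T'(\mathbf x)$. To see this, apply the selector to the members of $\mathrm{Sol}(K(\mathbf x))$ that extend $\Pi$ and lie in these domains on $\mathbf x$. By Theorem 3, $\lambda^+(\Pi\cup\pi)>1$.

Induction on $U^+$, with $\ell^+$ and $\Pi\cup\pi$, gives a set $Z^+$. Since $\pi(x)\in H_x$ on $W$, the set $Z=Z^+\cup\{x:\ell(x)>1\}$ is as required. ∎

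### 4.3 Computing the Roundings

We do not compute $\lambda$ exactly. We keep a list of subsets of $U$ and estimate $\lambda(P)$ by the least length of a listed refutation. Every finite estimate is attained by a known set. The only property of $\lambda$ that can fail is an inequality $\lambda(P)\le\ell(K)$ for a refutation $K$ of $P$. Whenever the proofs use such an inequality, the set $K$ is explicit. We test the inequality, and if it fails, we add $K$ to the list and restart.

All other steps can be followed in polynomial time.

- Projections and solutions are found by solving CSP instances, and polynomials are stored as tables.
- A minimal failing set $W'$ in Theorem 13 is found by deleting variables.
- The tree in Lemma 11 is found by enumerating its bounded part. The possible relations of its chains are computed by breadth-first search.
- Simon trees are found by dynamic programming.
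- The extremal choice in Lemma 9 is replaced by performing the improvements in its proof. There are polynomially many, and Lemma 7 is needed only to know that one exists.
- In Lemma 12, we select a source only when the proof of Theorem 13 produces a wide path.

Thus each argument by contradiction ends in a failed test or a newly selected source.

To bound the number of restarts, order the data of each induction level as follows.

1. The $\ell$-estimates for conditions on boundedly many variables, possibly together with $\Pi$. In Theorem 13 these include the functions $\varphi$ of all possible sources.
2. The selected sources and their functions $\varphi$.
3. The $\ell^+$-estimates.

The data of the next level come afterwards. Every restart lowers an estimate or adds a source. It leaves the earlier items unchanged, and the later items are rebuilt.

We round $\ell_1$ up to multiples of $1/N$, which at most doubles it. Each item can then change only polynomially often while the earlier ones stay fixed. The total number of items is constant, so the running time is polynomial.

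*Proof of the first part of Theorem 2.* Encode $I$ as a network with $n$ variables. For $k=1,2,\dots$, run the ellipsoid method on the weightings $\ell\ge0$ with $\|\ell\|\le k$ that give every unsatisfiable set weight at least 1. Given a candidate, apply Theorem 13 to $2\ell$, rounded up to multiples of $1/n$. Either $U\setminus Z$ is satisfiable, or the refutation of the empty assignment is a violated inequality. We succeed at the latest when $k\ge\mathrm{opt}^*(I)$. ∎

## 5 Approximation Algorithm for Near-Unanimity Languages

### 5.1 Selecting by First Occurrence

A sequence containing every element of $A$ induces a linear order on $A$, namely the order of first occurrences. In particular, let $R\subseteq A^2$ be a relation that projects onto $A$ on both sides. Every linear order on $R$ then induces two orders $\prec_1,\prec_2$ on $A$.

**Lemma 15.** *There is a map $\mathrm{sel}(C,\prec)\in A$, defined for nonempty subalgebras $C$ and linear orders $\prec$ on $A$, with the following properties.*

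1. *$\mathrm{sel}(\{a\},\prec)=a$.*
2. *If $P$ is an initial segment of $\prec$ and $C\subseteq\mathrm{Sg}(P)$, then $\mathrm{sel}(C,\prec)\in\mathrm{Sg}(P)$.*
3. *Let $R,\prec_1,\prec_2$ be as above, and let $Q\subseteq R$ be a nonempty relation with projections $Q_1,Q_2$. Then $(\mathrm{sel}(Q_1,\prec_1),\mathrm{sel}(Q_2,\prec_2))\in R$.*

*Proof.* Fix a large $T$. We first let the map depend on a surjective word $w\in A^T$ in place of an order.

For $0\le s\le T$, define an instance $\mathcal P_s$. Its variables are the pairs $(C,w)$, with domains $\mathrm{Sg}(C\cup\{w_1,\dots,w_s\})$. For all $Q\subseteq R$ as in property 3 and every surjective $w\in R^T$, impose the relation $\mathrm{Sg}(Q\cup\{w_1,\dots,w_s\})$ on the two projections of $(Q,w)$.

Fix each variable $(\{a\},w)$ to $a$. The instance $\mathcal P_0$ is arc consistent with these values, and increasing $s$ only relaxes it.

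For $s=1,\dots,T$, consider in turn the unfixed variables with $C\subseteq\mathrm{Sg}(w_1,\dots,w_s)$. The maps $(C,w)\mapsto w_i$, for $i\le s$, are solutions of $\mathcal P_s$. They generate solutions attaining every value of such a variable. Lemma 5 therefore lets us fix the variable while keeping arc consistency. At the end all variables are fixed, and the three properties hold for words.

A surjection $[T]\to[N]$ is *rigid* if its values first occur in increasing order. The Graham–Rothschild theorem [13] says the following for large $T$. For every colouring of the rigid surjections $[T]\to[q]$ with a fixed number of colours, there is a rigid $u:[T]\to[q^2]$ such that all $v\circ u$, with $v:[q^2]\to[q]$ rigid, have the same colour.

A rigid surjection onto $[q]$, together with an order $\prec$, determines a word. Colour the surjection by the table of selected values over all $(C,\prec)$, and let $\mathrm{sel}$ be the common table. Properties 1 and 2 are immediate. For property 3, enumerate $R$ in its order, pad this list to length $q^2$, and compose it with $u$. Both projections of the resulting word have the form $v\circ u$. ∎

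### 5.2 One Phase

Encode the input as a network with $n$ variables. Fix distributions $\mu_x$ on $A$ such that
$$\mu_x(a)\ge\frac1{nq}\ \text{ for all }x,a,\qquad \sum_x\ell(x)\le k+1,\quad\text{where }\ell(x)=\mu_x(A\setminus R_x). \tag{6}$$
We shall find either a solution of cost $O(k+1)$ or a hyperplane separating $\mu$ from the convex hull of the hard solutions. For each $x$, enumerate $A$ as $a_1,\dots,a_q$ in order of non-increasing $\mu_x$.

A sequence of hard solutions is *complete* if every value occurs at every variable. It then induces an order $\prec_x$ at each $x$. Fix one complete sequence $\mathcal C_\infty$.

**States.** A *state* consists of the following data.

- A partial assignment $\Pi$, whose variables are called *pinned*. From now on, $U$ is the set of unpinned variables, and only these keep their soft constraints.
- A sequence $\mathcal C$ of members of $\mathrm{Sol}(U)$. Let $A_j(x)$ be the subalgebra generated by their values at $x$ together with $a_1,\dots,a_j$.
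- A *level* $n_x\in\{0,\dots,q\}$ for each $x\in U$. If $\mathcal C$ is empty, all levels are positive.
- A value $\sigma(x,\prec)$ for every variable $x$ and every order $\prec$.

We require two properties.

**(S1)** For every complete sequence, $x\mapsto\sigma(x,\prec_x)$ is a hard solution extending $\Pi$.

**(S2)** If $x\in U$ and $P$ is a nonempty initial segment of $\prec$ with $A_{n_x}(x)\subseteq\mathrm{Sg}(P)$, then $\sigma(x,\prec)\in\mathrm{Sg}(P)$.

Initially, $\Pi$ and $\mathcal C$ are empty, all levels are 1, and $\sigma(x,\prec)$ is the first element of $\prec$.

Put $h_x=1/\mu_x(a_{n_x})$, or $h_x=0$ if $n_x=0$, and let $\ell'(x)=h_x\ell(x)$. Informally, about $h_x$ samples from $\mu_x$ generate $A_{n_x}(x)$, and about $\ell'(x)$ of them violate $R_x$. For a small constant $\beta>0$, define
$$c(x,j)=\frac{\beta^j\,\ell(x)}{\mu_x(a_j)},\qquad \Psi=\sum_{x\in U,\ n_x\ge1}c(x,n_x).$$
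Then $\|\ell'\|\le\beta^{-q}\Psi$, and initially $\Psi\le q(k+1)$. A phase halves $\Psi$ in four steps.

**Step 1: choosing the variables to pin.** By Theorem 2, we may assume that we know a set $Z_0$ of size $(k+2)^{O(1)}$ whose deletion makes the input satisfiable. If we do not obtain one, we reject.

Apply Theorem 13 to $\ell'/\beta$, rounded up to multiples of $1/n$. Add $Z_0\cap U$ to its output and call the result $Z$. This set has size $(k+2)^{O(1)}$.

Let $\mathcal C'$ be a sequence of members of $\mathrm{Sol}(U\setminus Z)$ attaining every value that occurs in $\mathrm{Sol}(U\setminus Z)$. Define $A'_j(x)$ from $\mathcal C'$. For every $a\notin A'_0(x)$, we have a refutation $K_{x,a}\subseteq U$ of $x=a$ with $\ell'(K_{x,a})\le\beta$.

**Step 2: a local distribution.** Consider nonnegative unknowns $\nu(p)$ and $\nu(p,x,a)$, for $p\in A^Z$, subject to
$$\sum_a\nu(p,x,a)=\nu(p),\qquad\sum_p\nu(p,x,a)=\mu_x(a),\qquad \nu(p,x,p(x))=\nu(p)\ \text{ for }x\in Z. \tag{7}$$

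A *list* is a pair $(x,B)$ with $B$ a subalgebra, and it demands $x\in B$. Suppose that no hard solution extends $p$, has $x=a$, and satisfies a set $\mathcal L$ of lists. We then have the *list inequality*
$$\nu(p,x,a)\le\sum_{(x',B)\in\mathcal L}\ \sum_{b\notin B}\nu(p,x',b). \tag{8}$$
We also include the version without the condition $x=a$, which has $\nu(p)$ on the left. Every distribution on hard solutions with marginals $\mu$ satisfies (7) and (8).

For now, let $\nu$ be any solution of (7). We either finish the phase or find a violated list inequality.

Write $\nu(x,a\mid p)=\nu(p,x,a)/\nu(p)$. Consider a sequence $p_1,p_2,\dots$ with all $\nu(p_s)>0$. For $x\in U$, let $t_x\ge0$ be least such that $\sum_{s\le t_x}\nu(x,a_j\mid p_s)\ge1$ for all $j\le n_x$. Put
$$\xi(x,a)=\sum_{s\le t_x}\nu(x,a\mid p_s),\qquad\bar\xi(x,a)=h_x\mu_x(a).$$
We extend $\xi$ additively to sets of values.

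**Lemma 16.** *Given a linear form $f$ with nonnegative coefficients, one can find a sequence of polynomial length such that $f(\xi)\le6q\,f(\bar\xi)$ and $\sum_x\xi(x,A\setminus R_x)\le6q\|\ell'\|$.*

*Proof.* Consider the three forms $f$, $\sum_x\xi(x,A\setminus R_x)$ and $\sum_x\xi(x,A)$. The last one equals $\sum_x t_x$. A form that vanishes at $\bar\xi$ also vanishes at $\xi$. Scale each of the others to have value 1 at $\bar\xi$, and let their sum be $\sum\kappa(x,a)\xi(x,a)$. Put $\kappa_x=\sum_a\kappa(x,a)\mu_x(a)$.

Build the sequence one term at a time, with $\xi$ denoting the sums so far, and track
$$\sum_{x,a}\kappa(x,a)\xi(x,a)+\sum_x\kappa_x\sum_{j\le n_x:\ \xi(x,a_j)<1}\frac{2-\xi(x,a_j)}{\mu_x(a_j)}.$$
Initially this is at most $6q$. Suppose the next term is drawn from $\nu$. For each unfinished $x$, the first part rises by $\kappa_x$ in expectation, and the second falls by at least $\kappa_x$. So we can always choose a term that does not increase the total. Since $h_x\le nq$, the third form bounds the length of the sequence. ∎

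We specify $f$ in Step 4.

**Step 3: pinning.** For $x\in Z$, let $\prec_x$ be induced by $\mathcal C$, followed by $p_1,p_2,\dots$, followed by $\mathcal C_\infty$. Extend $\Pi$ to $\Pi'$ by setting $x=\sigma(x,\prec_x)$.

By (S2), this value lies in $R_x$ unless $p_s(x)\notin R_x$ for some $s\le t_x$. In that case $\xi(x,A\setminus R_x)\ge1$. Hence **the new pins violate at most $6q\|\ell'\|$ constraints**.

**Lemma 17.** *Let $\mathcal L$ be a set of lists $(x,B)$ with $x\in U$ and $B\supseteq A_0(x)$. Suppose that $\sum_{(x,B)\in\mathcal L}\xi(x,A\setminus B)<1$. Then we can find either a hard solution that extends $\Pi'$ and satisfies $\mathcal L$, or a violated list inequality.*

*Proof.* Let $\mathcal L_s=\{(x,B)\in\mathcal L:t_x\ge s\}$. For each $s$, form a *block* of hard solutions that extend $p_s$ and satisfy $\mathcal L_s$. The block contains one such solution with $x=a$ for every pair $(x,a)$ for which one exists. Test (8) for all other pairs, and test its second version if the block is empty. Assume that all tests pass.

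Every block is then nonempty, since the sum in the hypothesis is less than 1. Moreover, each $a_j$ with $j\le n_x$ occurs at $x$ within the first $t_x$ blocks. Otherwise, dividing (8) by $\nu(p_s)$ and summing over $s\le t_x$ would give
$$1\le\xi(x,a_j)\le\sum_{(x',B)\in\mathcal L}\xi(x',A\setminus B)<1.$$

Concatenate $\mathcal C$, the blocks, and $\mathcal C_\infty$. On $Z$ this sequence induces the orders used for pinning. So (S1) yields a hard solution extending $\Pi'$.

Let $(x,B)\in\mathcal L$. The values at $x$ up to the end of block $t_x$ lie in $B$, and they generate a superset of $A_{n_x}(x)$. By (S2), the solution satisfies $(x,B)$. ∎

If $\|\ell'\|<1/(6q)$, apply Lemma 17 to all lists $(x,R_x)$ with $x\in U$. Unless we find a violated inequality, we obtain a solution that violates only constraints of pinned variables. We output it.

**Step 4: the next state.** Now assume that $\|\ell'\|\ge1/(6q)$. For $x\in U\setminus Z$ and $1\le j\le q$, define
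$$w(x,j)=\begin{cases}\xi(x,a_j)&\text{if }j>n_x,\\[2pt] \sum_{a\notin A_0'(x)}\ \sum_{x'\in K_{x,a}}\xi(x',A\setminus R_{x'})&\text{if }j=n_x,\\[2pt] 0&\text{if }j<n_x.\end{cases}$$

The form used in Lemma 16 is $f=\sum_{x,j}c(x,j)w(x,j)$. We evaluate it at $\bar\xi$. Variables with $n_x=0$ contribute nothing. For the others, each term with $j>n_x$ is at most $\beta c(x,n_x)$, and the term with $j=n_x$ is at most $q\beta c(x,n_x)$. Hence
$$f(\xi)\le12q^2\beta\,\Psi. \tag{9}$$

Build an *ordered network* as follows.

- Its variables are the triples $(x,\prec,i)$ with $1\le i\le q$. Hard equalities join the triples that differ only in $i$.
- For every hard constraint $R(x,y)$ and every linear order on $R$, impose $R$ on $(x,\prec_1,1)$ and $(y,\prec_2,1)$.
- Pin all copies of the variables of $\Pi'$ to their values.
- Let $x\in U\setminus Z$, and let $B$ be generated by the first $i$ elements of $\prec$. If $A_0'(x)\subseteq B\ne A$, give $(x,\prec,i)$ the soft constraint $B$.

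By Lemma 15, this network has a selector.

For such a soft constraint, let $j_B$ be the largest $j$ with $A'_j(x)\subseteq B$. Give the constraint length $2\sum_{j>j_B}w(x,j)$. Choose $j^*>j_B$ maximizing $w(x,j^*)$, and give the constraint cost $c(x,j^*)$. The sum of cost times length is $O(f(\xi))$. Round the lengths up to multiples of $1/N$ for a large $N=n^{O(1)}$, and apply Theorem 14.

*Case 1: we obtain a refutation of length at most 1.* Every hard solution of the original network lifts to the ordered network. So no hard solution extends $\Pi'$ and satisfies the lists $(x,B)$ of the refutation.

If $j_B\ge n_x$, then $\xi(x,A\setminus B)$ is at most half the length of the constraint. If $j_B<n_x$, replace the list by the soft constraints in the sets $K_{x,a}$, for $a\notin A'_0(x)$. These imply the list. Their total $\xi$-weight is at most $w(x,n_x)$, which is again at most half its length.

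The resulting lists have weight at most $1/2$, and they cannot be satisfied together with $\Pi'$. Lemma 17 therefore yields a violated inequality.

*Case 2: we obtain a deletion set.* Let $\sigma'$ be a solution of the remaining ordered network that respects the pins. Let $n'_x$ be the largest $j^*$ among the deleted constraints of $x$, or 0 if there are none.

We claim that $(\Pi',\mathcal C',n',\sigma')$ is a state. A complete sequence orders every hard relation by first occurrence, with the missing tuples placed last. This gives (S1). If $B\supseteq A'_{n'_x}(x)$, then $j^*>j_B\ge n'_x$, so the constraint $B$ was not deleted. This gives (S2).

The new potential is at most the cost of the deletion set. By (9), this cost is $O(\beta\Psi+n^2/N)$, where the constant does not depend on $\beta$. We also have $\Psi\ge\beta^q/(6q)$. Choosing $\beta$ small and then $N$ large makes the new potential at most $\Psi/2$.

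### 5.3 Finding the Distributions

We use the ellipsoid method in the following standard form [14]. Suppose an oracle, given a point, either stops the computation or returns a violated inequality of bounded encoding length. Then after polynomially many calls, either the computation has stopped or the returned inequalities are infeasible.

*Proof of Theorem 1(1).* The case $k=0$ is a satisfiability test, so let $k\ge1$. Fix $\mu$ satisfying (6).

In each phase, run the ellipsoid method on (7), using Steps 2–4 as the oracle. Either the phase is completed, or (7) together with the generated list inequalities is infeasible.

In the latter case, Farkas' lemma gives a linear inequality in the marginals that is violated by $\mu$. It is valid for every distribution on hard solutions. Since $\mu$ occurs only on the right-hand side of (7), the inequality can be chosen with encoding length $2^{k^{O(1)}}n^{O(1)}$, independently of $\mu$.

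If this never happens, we output a solution after $O(\log(k+2))$ phases. The potential halves in each phase, so the number of violated constraints is at most
$$\sum_{\text{phases}}6q\beta^{-q}\Psi\le12q^2\beta^{-q}(k+1)=O(k).$$

Finally, run the ellipsoid method on (6), with this whole procedure as the oracle. Suppose that some hard solution $\psi$ has cost at most $k$. Take $\psi$ with probability $1-1/n$ and a uniformly random hard solution otherwise. The marginals of this distribution satisfy (6) and all returned inequalities. So we either find a solution of cost $O(k)$ or correctly reject.

Each linear system has $2^{k^{O(1)}}n$ unknowns, and the ellipsoid method is nested only twice. This gives the stated running time. ∎

## 6 Lower Bounds

Let $\Gamma$ be a core on $D$ without an NU polymorphism, and let $\mathbf D$ be its algebra of idempotent polymorphisms. Every relation preserved by $\mathbf D$ is pp-definable from $\Gamma$, equality and constants.

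A *pinning instance* has satisfiable hard constraints, taken from a fixed finite set of relations preserved by $\mathbf D$, and soft constraints of the form $x=a$. We define $\mathrm{opt}$ and $\mathrm{opt}^*$ for it with respect to the soft constraints.

**Lemma 18.** *A pinning instance $I$ can be turned in polynomial time into an instance $I'$ of $\mathrm{MinCSP}(\Gamma)$ with $\mathrm{opt}(I)\le\mathrm{opt}(I')=O(\mathrm{opt}(I))$ and $\mathrm{opt}^*(I')=O(\mathrm{opt}^*(I))$.*

*Proof.* Add variables $v_a$ for $a\in D$. Impose the *canonical* constraints $R(v_{a_1},\dots,v_{a_r})$, for all $R\in\Gamma$ and $(a_1,\dots,a_r)\in R$, as hard constraints. They force $a\mapsto v_a$ to be an automorphism, which we may normalize to the identity.

Replace the hard constraints of $I$ by their pp-definitions. Implement equalities and constants by identifying variables. Replace a soft constraint $x=a$ by a soft copy of the canonical constraints with $x$ in place of $v_a$. Since $\Gamma$ is a core, this copy is satisfied exactly when $x=a$.

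Finally, replace each hard constraint by more copies than there are soft constraints. For the bound on $\mathrm{opt}^*$, give every soft constraint the weight of the constraint it came from. ∎

### 6.1 The Non-Modular Case

We use the following test of Dent, Kearnes and Szendrei [12]. Let $\Sigma$ be a set of identities that includes idempotence. Whenever $\Sigma$ implies $t(w_1,\dots,w_r)=x$ for variables with $w_i\ne x$, add the identity saying that $t$ does not depend on its $i$th argument. If the enlarged set implies $x=y$, then every variety with terms satisfying $\Sigma$ is congruence modular.

Suppose that the variety generated by $\mathbf D$ is not congruence modular. Its free algebra on generators $\mathsf x,\mathsf y$ is a subalgebra of $\mathbf D^{D^2}$. So a variable over this algebra can be represented by $|D|^2$ ordinary variables. Let
$$R=\mathrm{Sg}\{(\mathsf x,\mathsf x,\mathsf x),\ (\mathsf y,\mathsf y,\mathsf x),\ (\mathsf x,\mathsf y,\mathsf y),\ (\mathsf x,\mathsf x,\mathsf y),\ (\mathsf y,\mathsf y,\mathsf y)\}.$$

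Given a Hitting Set instance, introduce a variable $w_e$ for each element $e$, with the soft constraints expressing $w_e=\mathsf x$. For each set $\{e_1,\dots,e_r\}$, take fresh variables $z_0,\dots,z_r$ and add the hard constraints
$$z_0=\mathsf x,\qquad z_r=\mathsf y,\qquad R(z_{i-1},z_i,w_{e_i})\quad(1\le i\le r).$$
A hitting set gives a solution. Put $w_e=\mathsf y$ on its elements, and let each chain switch from $\mathsf x$ to $\mathsf y$ at one of them.

Conversely, suppose that a chain is satisfied with all $w_{e_i}=\mathsf x$. Then there are idempotent terms $t_1,\dots,t_r$ with
$$t_i(x,x,y,y,y)=x,\qquad t_i(x,y,y,x,y)=t_{i+1}(x,y,x,x,y),$$
$$t_1(x,y,x,x,y)=x,\qquad t_r(x,y,y,x,y)=y.$$
By the first identity, the test makes each $t_i$ independent of its third argument. The other identities then imply $x=y$, contradicting non-modularity.

So the elements with $w_e\ne\mathsf x$ always form a hitting set. The two optima agree within a factor of $|D|^2$.

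### 6.2 The Modular Case

Suppose that the variety is congruence modular. Barto [2] proved that a finite, finitely related algebra in a congruence distributive variety has an NU term. So our variety is not congruence distributive. A modular meet-semidistributive lattice is distributive, so the variety is not congruence meet-semidistributive either.

For a finite idempotent algebra, this has the following consequence [17, 23, 24]. Some quotient of a subalgebra can be identified with a nonzero vector space over a prime field $\mathbb F_p$, on which all operations are affine. Hence the preimages of the relation $x+y=z$ and of all singletons are preserved by $\mathbf D$.

In MLD over $\mathbb F_p$, we seek a solution of minimum Hamming weight to a solvable system $Mx=b$. Identify $\mathbb F_p$ with a line in the vector space. Write the system as hard constraints using $x+y=z$ and constants. Add a soft constraint setting each $x_j$ to a fixed representative of zero. Projecting linearly onto the line shows that the optimum is unchanged.

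*Proof of Theorem 1(2).* Combine the two constructions with Lemma 18. Approximation within any constant is W[1]-hard for Hitting Set [18], and for MLD over every prime field [4, Theorem 5.1]. ∎

*Proof of the second part of Theorem 2.* In the non-modular case, take all $n$-element subsets of a $2n$-element set. The optimum is $n+1$, while weight $1/n$ per element is a fractional solution.

In the modular case, let the rows of $M$ be a basis of a code of length $n$, dimension $\Omega(n)$ and distance $\Omega(n)$. Such codes exist by the Gilbert–Varshamov bound. Every unsatisfiable set of soft constraints contains the support of a nonzero codeword, so $\mathrm{opt}^*=O(1)$. There are at most $(np)^h$ vectors of weight at most $h$. Hence some right-hand side $b$ requires weight $\Omega(n/\log n)$. Lemma 18 finishes both cases. ∎

## 7 Discussion

Theorem 1 confirms the pattern observed in [7]: Hitting Set and MLD are the only obstacles to constant-factor FPT-approximation of finite-domain MinCSP. For equations over a finite ring, the language is preserved by $x-y+z$, and an NU polymorphism is then equivalent to a majority polymorphism.

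Three questions are not settled here.

1. Our approximation factor is a very large function of $\Gamma$. What is the best factor? This includes the question of which problems are exactly solvable in FPT time.
2. Can the running time be reduced to $2^{O(k)}n^{O(1)}$?
3. What is the classification for general-valued CSPs, where some relations occur only as hard constraints? Our algorithm still applies when one NU operation preserves all feasibility relations and all zero sets. That condition is no longer necessary, as hard Horn clauses with soft constraints $x=0$ show.

## References

1. K. A. Baker and A. F. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. *Math. Z.* 143, 1975.
2. L. Barto. Finitely related algebras in congruence distributive varieties have near unanimity terms. *Canad. J. Math.* 65, 2013.
3. L. Barto, M. Kozik and R. Willard. Near unanimity constraints have bounded pathwidth duality. LICS 2012.
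4. A. Bhattacharyya, É. Bonnet, L. Egri, S. Ghoshal, Karthik C. S., B. Lin, P. Manurangsi and D. Marx. Parameterized intractability of Even Set and Shortest Vector Problem. *J. ACM* 68, 2021.
5. É. Bonnet, L. Egri, B. Lin and D. Marx. Fixed-parameter approximability of Boolean MinCSPs. arXiv:1601.04935.
6. S. Bova, H. Chen and M. Valeriote. Generic expression hardness results for primitive positive formula comparison. *Inf. Comput.* 222, 2013.
7. K. K. Dabrowski, P. Jonsson, S. Ordyniak, G. Osipov and M. Wahlström. Towards a parameterized approximation dichotomy of MinCSP for linear equations over finite commutative rings. arXiv:2410.09932.
8. K. K. Dabrowski, P. Jonsson, S. Ordyniak, G. Osipov and M. Wahlström. Optimal FPT-approximability for modular linear equations. arXiv:2604.10369.
9. V. Dalmau, M. Kozik, A. Krokhin, K. Makarychev, Y. Makarychev and J. Opršal. Robust algorithms with polynomial loss for near-unanimity CSPs. arXiv:1607.04787.
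10. V. Dalmau, A. Krokhin and R. Manokaran. Towards a characterization of constant-factor approximable finite-valued CSPs. arXiv:1610.01019.
11. I. DeHaan, N. Huang and E. Lee. On the constant-factor approximability of minimum cost constraint satisfaction problems. arXiv:2507.08693.
12. T. Dent, K. A. Kearnes and Á. Szendrei. An easy test for congruence modularity. *Algebra Universalis* 67, 2012.
13. R. L. Graham and B. L. Rothschild. Ramsey's theorem for $n$-parameter sets. *Trans. Amer. Math. Soc.* 159, 1971.
14. M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
15. A. Gupta. Improved results for directed multicut. SODA 2003.
16. V. Guruswami and A. K. Sinop. Faster SDP hierarchy solvers for local rounding algorithms. FOCS 2012.
17. D. Hobby and R. McKenzie. *The Structure of Finite Algebras.* AMS, 1988.
18. Karthik C. S., B. Laekhanukit and P. Manurangsi. On the parameterized complexity of approximating Dominating Set. *J. ACM* 66, 2019.
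19. E. J. Kim, S. Kratsch, M. Pilipczuk and M. Wahlström. Flow-augmentation III: Complexity dichotomy for Boolean CSPs parameterized by the number of unsatisfied constraints. arXiv:2207.07422.
20. M. Kozik. Weak consistency notions for all the CSPs of bounded width. arXiv:1605.00565.
21. M. Kozik and S. Živný. Constant-factor approximation of MinCostCSP with a conservative majority polymorphism. arXiv:2607.10667.
22. I. Simon. Factorization forests of finite height. *Theoret. Comput. Sci.* 72, 1990.
23. Á. Szendrei. A survey on strictly simple algebras and minimal varieties. In *Universal Algebra and Quasigroup Theory*, Heldermann, 1992.
24. M. Valeriote. A subalgebra intersection property for congruence distributive varieties. *Canad. J. Math.* 61, 2009.
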